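\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Jac}{\mathcal{R}}
\newcommand{\SL}{\widetilde{\mathrm{SL}}_2(\mathbb{R})}

\begin{document}

\title{Blair's conjecture through bi-contact geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

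\begin{abstract}
Blair conjectured that a Riemannian metric compatible with a contact form has some positive sectional curvature, unless it is flat and three-dimensional. We prove this for closed manifolds of dimension $3$, $5$ and $7$. In dimension $3$ we classify the compatible metrics of nonpositive Ricci curvature on closed manifolds: they are locally homogeneous and form two explicit one-parameter families. In particular, no compatible metric on a closed $3$-manifold has negative Ricci curvature. The proofs compare the amount of twisting that a bi-contact structure around the Reeb field can absorb with the amount that Stokes' theorem requires.
\end{abstract}

\maketitle

\section{Introduction}

Compatible metrics are the usual way of bringing curvature into contact geometry. Every contact form has an infinite-dimensional space of them, yet nonpositive curvature has proved very hard to find there. The $3$-torus carries a flat compatible metric, and Blair \cite{Bl1} showed that there are no flat ones in higher dimensions. He proposed that this is the whole story (see \cite[Chapter 7]{Bl2} and \cite{Kr}).

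\begin{conjecture}[Blair]
\label{conj}
A compatible metric of nonpositive sectional curvature is flat and three-dimensional.
\end{conjecture}

Krouglov \cite{Kr} found a local counterexample, so a global hypothesis is needed, and we consider closed manifolds. Strictly negative curvature is then ruled out by Zeghib's work on geodesic foliations \cite{Ze}; see also \cite{Ru}. Olszak \cite{Ol} treated constant curvature and Lotta \cite{Lo} homogeneous manifolds. In dimension $3$, Krouglov proved the conjecture for overtwisted contact structures, and Etnyre, Komendarczyk and Massot \cite{EKM} showed that any counterexample is universally tight. To our knowledge the closed case has remained open in every dimension.

We settle it in dimension $3$, where an assumption on the Ricci curvature turns out to be enough. The models $G(\lambda,a)$ below are unimodular Lie groups with a left-invariant contact form and compatible metric, defined in Section~\ref{sec:models}.

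\begin{maintheorem}
\label{thm:ricci}
Let $g$ be a metric compatible with a contact form $\alpha$ on a closed connected $3$-manifold $M$, and suppose that $\Ric\le 0$. Then the universal cover of $(M,\alpha,g)$ is $G(\lambda,0)$ for some $\lambda\ge1$, or $G(1,a)$ for some $a\ge0$. In particular, $g$ is locally isometric to a left-invariant metric on $\SL$, on $\mathrm{Sol}$ or on $\widetilde{E}(2)$, and its Ricci tensor has rank at most one.
\end{maintheorem}

All of these models have compact quotients, so the list is sharp.

\begin{maincorollary}
\label{cor:blair}
Conjecture~\ref{conj} holds for closed $3$-manifolds. Moreover, no compatible metric on a closed $3$-manifold has negative Ricci curvature.
\end{maincorollary}

By contrast, every closed $3$-manifold carries some metric of negative Ricci curvature \cite{GY}.

Our argument has a parallel in Salmoiraghi's bi-contact surgery \cite{Sal}. There, a Reeb field is tangent to a second contact structure, which rotates monotonically along the Reeb orbits. A Dehn twist in one direction speeds this rotation up. A twist in the other direction slows it down, and the surgery yields an Anosov flow as long as the available rotation is not used up. A similar balance appears here, with parallel transport in the role of the Dehn twist. Nonpositive curvature places the Reeb field in two plane fields that rotate towards each other, and it bounds their twist relative to parallel transport. Stokes' theorem then forces more twist than the bound allows. That negative curvature along the Reeb field produces a bi-contact structure was observed by Blair and Perrone \cite{BP} and developed by Hozoori \cite{Ho1}. The comparison of the two amounts of twist is what we add.

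In higher dimensions the two plane fields are replaced by a pair of Lagrangian subbundles of the contact structure.

\begin{maintheorem}
\label{thm:57}
Every compatible metric on a closed contact manifold of dimension $5$ or $7$ has some positive sectional curvature.
\end{maintheorem}

We do not prove the conjecture in dimension $9$ or more. There the method gives the following statement, in which metrics are normalized as in Definition~\ref{def:compatible}.

\begin{maintheorem}
\label{thm:all}
A compatible metric on a closed contact manifold of dimension at least $5$ has either a plane of positive curvature, or a plane containing the Reeb field with curvature less than $-(1+\sqrt5)$.
\end{maintheorem}

Finally, the curvature along the Reeb field alone gives no such rigidity.

\begin{maintheorem}
\label{thm:anosov}
Suppose that a contact form $\alpha$ on a closed $3$-manifold has an Anosov Reeb flow. For all small $\epsilon>0$, the form $\epsilon\alpha$ has a compatible metric in which every plane containing the Reeb field is negatively curved.
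\end{maintheorem}

This applies to the contact Anosov flows produced by surgery in \cite{FH} and \cite{Sal}, some of which live on hyperbolic manifolds. On those, Theorem~\ref{thm:ricci} shows that every compatible metric has some positive Ricci curvature.

\section{Compatible metrics, Reeb flows and bi-contact structures}
\label{sec:background}

All objects are smooth. We write $\Rm(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $\Rm(X,Y,Z,W)=g(\Rm(X,Y)Z,W)$. An orthonormal pair $x,y$ spans a plane of curvature $K(x,y)=\Rm(x,y,y,x)$. For a $1$-form $\beta$ we use $d\beta(X,Y)=X\beta(Y)-Y\beta(X)-\beta([X,Y])$.

\subsection{Contact forms and compatible metrics}
Let $\alpha$ be a contact form on a manifold $M$ of dimension $2n+1$, with contact structure $\xi=\ker\alpha$ and Reeb field $R$.

\begin{definition}
\label{def:compatible}
A metric $g$ is \emph{compatible} with $\alpha$ if $\alpha=g(R,\cdot)$ and there is an endomorphism $J$ of $\xi$ with $J^2=-1$ and
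\[
d\alpha(x,y)=2g(Jx,y)\qquad\text{for all }x,y\in\xi .
\]
\end{definition}

These are the associated metrics of \cite{Bl2}. Some authors allow any positive constant in place of $2$. A constant rescaling of $\alpha$ and $g$ reduces that case to ours and does not change the sign of any curvature. We put $\omega=\frac12d\alpha$, so that the Riemannian volume form is $\alpha\wedge\omega^n/n!$. Functions are integrated with respect to this form.

\subsection{Curvature along the Reeb flow}
Let $A=\nabla R$, and let $\Jac x=\Rm(x,R)R$ be the Jacobi operator on $\xi$. A dot denotes $\nabla_R$. The next lemma is standard \cite{Bl2}, and we include the proof to fix signs.

\begin{lemma}
\label{lem:basic}
We have $\nabla_RR=0$, $\Div R=0$ and $\dot J=0$. On $\xi$ we have $A=J+\sigma$, where $\sigma$ is symmetric and anticommutes with $J$, and
\begin{equation}
\label{eq:jacobi}
\Jac=1-\sigma^2-\dot\sigma .
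\end{equation}
In particular, for every unit vector $x\in\xi$,
\begin{equation}
\label{eq:sum}
K(R,x)+K(R,Jx)=2-2|\sigma x|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $R$ has unit length, $A$ takes values in $\xi$. The identity $d\alpha(X,Y)=g(AX,Y)-g(AY,X)$ shows that $AR=0$ and that the skew part of $A|_\xi$ is $J$. The symmetric part $\sigma$ satisfies $\Lie_Rg=2g(\sigma\cdot,\cdot)$ on $\xi$.

From $\Lie_Rd\alpha=0$ we get $\Lie_RJ=-2\sigma J$. Differentiating $J^2=-1$ then gives $\sigma J=-J\sigma$, so $\Div R=\tr\sigma=0$. Every endomorphism $B$ of $\xi$ satisfies
\begin{equation}
\label{eq:lie}
\dot B=\Lie_RB+[A,B],
\end{equation}
and hence $\dot J=-2\sigma J+[\sigma,J]=0$.

The definition of curvature gives $\Jac=-\dot A-A^2$. Here $\dot A=\dot\sigma$ and $A^2=\sigma^2-1$, which proves \eqref{eq:jacobi}. Equation \eqref{eq:sum} follows because $\sigma^2$ commutes with $J$ while $\dot\sigma$ anticommutes with it.
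\end{proof}

\subsection{Bi-contact structures}
A \emph{bi-contact structure} on an oriented $3$-manifold consists of a positive and a negative contact structure that are transverse to each other. Mitsumatsu \cite{Mit} and Eliashberg--Thurston \cite{ET} identified the flows along their intersection as the projectively Anosov flows. Hozoori \cite{Ho3} showed that Anosovity can be read from the Reeb fields of the two structures. This criterion underlies the surgeries of \cite{Sal} and \cite{BST}. Our proofs do not quote these results. They use only the rates at which the two plane fields rotate.

\section{The homogeneous models}
\label{sec:models}

For real numbers $\lambda\ge1$ and $a$, let $G(\lambda,a)$ be the simply connected Lie group whose Lie algebra has a basis $R,e,f$ with
\begin{equation}
\label{eq:model}
[e,f]=-2R,\qquad [R,e]=-(\lambda+1-a)f,\qquad [R,f]=-(\lambda-1+a)e .
\end{equation}
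Give it the left-invariant metric in which this basis is orthonormal, and let $\alpha$ be dual to $R$. Then $d\alpha(e,f)=2$ and $d\alpha(R,\cdot)=0$. So $\alpha$ is a contact form with Reeb field $R$, and the metric is compatible, with $Je=f$. These are among the spaces studied in \cite{BKP}.

By Milnor's formula for unimodular groups \cite[Theorem 4.3]{Mi}, the Ricci tensor is diagonal in this basis, with
\[
\Ric(R,R)=2(1-\lambda^2),\qquad \Ric(e,e)=2a(\lambda-1),\qquad \Ric(f,f)=-2a(\lambda+1).
\]
Thus $\Ric\le0$ exactly when $a=0$, or $\lambda=1$ and $a\ge0$. In these cases $\Ric$ has rank at most one. The signs of the structure constants identify the groups as follows.
\begin{enumerate}
\item $G(1,0)$ is $\widetilde E(2)$, the universal cover of the group of motions of the plane, with a flat metric.
\item $G(1,2)$ is $\mathrm{Sol}$.
\item The remaining members of the two families are $\SL$.
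\end{enumerate}
Each of these groups has cocompact lattices. For $\lambda>1$, the frame of $G(\lambda,0)$ is a rescaling of the canonical frame of a hyperbolic geodesic flow. The planes $\langle R,e\rangle$ and $\langle R,f\rangle$ then form the standard bi-contact structure of that flow, as in \cite[Section 3]{Sal}.

\section{The bi-contact structure of a compatible metric}
\label{sec:twist}

Throughout this section we assume that
\begin{equation}
\label{eq:H}
K(R,x)+K(R,Jx)\le0\qquad\text{for every unit vector }x\in\xi .
\end{equation}
This holds if $K\le0$. In dimension $3$ it says that $\Ric(R,R)\le0$.

\subsection{Sketch of the argument}
In dimension $3$, condition \eqref{eq:H} singles out a frame $R,e,f$ and a function $\lambda\ge1$. The frame turns at some rate $a$ relative to parallel transport along $R$. If $K\le 0$, the planes containing $R$ impose the bound $2a\le(\lambda^2-1)/\lambda$. The contact planes, through Stokes' theorem, require $\int 2a\ge\int(\lambda^2-1)$. Both can hold only if $\lambda\equiv1$.

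\subsection{Definition of the frame and of its twist}
The endomorphism $h=\sigma J$ of $\xi$ is symmetric and anticommutes with $J$. It satisfies $\sigma=Jh$ and $h^2=\sigma^2$. By \eqref{eq:sum} and \eqref{eq:H}, all its eigenvalues have absolute value at least $1$. The eigenspaces with positive eigenvalue therefore add up to a smooth subbundle $E\subset\xi$ of rank $n$, and $\xi=E\oplus JE$ orthogonally.

Let $e_1,\dots,e_n$ be a local orthonormal frame of $E$, and put $f_i=Je_i$.

\begin{definition}
The \emph{twist form} is $\theta(X)=\sum_i g(\nabla_Xe_i,f_i)$. The \emph{twist} is the function $a=\theta(R)$.
\end{definition}

Since $E\perp JE$, each $g(\nabla_Xe_i,f_j)$ is the value of a bilinear form on $E$, and $\theta(X)$ is its trace. Hence $\theta$ does not depend on the frame. It is a smooth $1$-form on all of $M$, whether or not $E$ is orientable.

When computing at a point, we choose the frame so that $he_i=\lambda_ie_i$ at that point, with $\lambda_i\ge1$. Then $hf_i=-\lambda_if_i$, and
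\begin{equation}
\label{eq:A}
Ae_i=(\lambda_i+1)f_i,\qquad Af_i=(\lambda_i-1)e_i .
\end{equation}
We put $a_i=g(\dot e_i,f_i)$, so that $a=\sum_ia_i$.

\begin{lemma}
\label{lem:budget}
We have $K(R,e_i)=1-\lambda_i^2+2\lambda_ia_i$ and $K(R,f_i)=1-\lambda_i^2-2\lambda_ia_i$.
\end{lemma}

\begin{proof}
Since $h$ preserves $E$, the function $g(he_i,f_i)$ vanishes identically. Differentiating along $R$ gives
\[
g(\dot he_i,f_i)=-g(\dot e_i,hf_i)-g(he_i,\dot f_i)=2\lambda_ia_i .
\]
As $\dot\sigma=J\dot h$, we obtain $g(\dot\sigma e_i,e_i)=-2\lambda_ia_i$. Now apply \eqref{eq:jacobi} and \eqref{eq:sum}.
\end{proof}

\begin{remark}
Let $n=1$ and drop the indices. By \eqref{eq:A}, the last two relations of \eqref{eq:model} hold, with $\lambda$ and $a$ now functions. So along the Reeb flow the planes $\langle R,e\rangle$ and $\langle R,f\rangle$ rotate towards each other, at rates $\lambda+1-a$ and $\lambda-1+a$. As with the shear in \cite{Sal}, the twist adds to one rate what it takes from the other. If $\Jac\le0$, Lemma~\ref{lem:budget} gives $|a|\le(\lambda^2-1)/2\lambda\le\lambda-1$. Both rates are then nonnegative, and the two plane fields form a bi-contact structure wherever $\lambda>1$.
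\end{remark}

\subsection{The total twist}
Put $T=\sum_j d\theta(e_j,f_j)$. This is the trace of $d\theta|_\xi$ with respect to $\omega$, and does not depend on the frame.

\begin{proposition}
\label{prop:stokes}
If $M$ is closed, then $\int_MT=2n\int_Ma$.
\end{proposition}

\begin{proof}
Stokes' theorem applied to $\alpha\wedge\theta\wedge\omega^{n-1}$ gives
\[
\int_M\alpha\wedge d\theta\wedge\omega^{n-1}=2\int_M\theta\wedge\omega^n .
\]
The integrand on the left is $(n-1)!\,T$ times the volume form. The form $\theta\wedge\omega^n$ is $n!\,a$ times the volume form.
\end{proof}

To express $T$ through curvature, let $D_Xy=\nabla_Xy+g(AX,y)R$ be the induced metric connection on $\xi$, and put $P_X=D_XJ$. Each $P_X$ is skew and anticommutes with $J$. For an orthonormal basis $x_1,\dots,x_{2n}$ of $\xi$, define $|P|^2=\sum_{k,l}|P_{x_k}x_l|^2$ and
\[
S=\sum_{k,l}\Rm(x_k,x_l,x_l,x_k),\qquad S^*=\frac12\sum_{k,l}\Rm(x_k,Jx_k,Jx_l,x_l).
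\]

\begin{lemma}
\label{lem:P}
For $x\in\xi$ we have $P_{Jx}=P_xJ$.
\end{lemma}

\begin{proof}
For $x,y,z\in\xi$, put $t(x,y,z)=g(P_xy,z)=(\nabla_x\omega)(y,z)$, and extend $t$ complex linearly. Because $P_x$ anticommutes with $J$, the tensor $t$ vanishes when its last two arguments have opposite types. Because $d\omega=0$, its cyclic sum vanishes. If $y$ and $z$ have the same type and $x$ has the opposite type, the cyclic sum reduces to $t(x,y,z)$, which is therefore zero. So $t$ has type $(3,0)+(0,3)$, and $t(Jx,y,z)=t(x,Jy,z)$.
\end{proof}

\begin{lemma}
\label{lem:T}
We have $T=-\frac12S^*+\frac18|P|^2+\sum_i(\lambda_i^2-1)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the connection matrix of $D$ in the frame $e_i,f_i$. In this frame $J$ is constant, so $P_X=[\Gamma_X,J]$. Every skew endomorphism $B$ of $\xi$ satisfies $\sum_ig(Be_i,f_i)=-\frac12\tr(JB)$. In particular $\theta=-\frac12\tr(J\Gamma)$.

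The curvature of $D$ is $\Rm^D(X,Y)=d\Gamma(X,Y)+[\Gamma_X,\Gamma_Y]$. Expanding the commutators shows that $\tr(JP_XP_Y)=2\tr(J[\Gamma_X,\Gamma_Y])$. Hence
\[
d\theta(X,Y)=\sum_ig(\Rm^D(X,Y)e_i,f_i)+\tfrac14\tr(JP_XP_Y).
\]
The Gauss equation for $\xi$ reads
\[
g(\Rm^D(X,Y)y,z)=\Rm(X,Y,y,z)+g(AY,y)g(AX,z)-g(AX,y)g(AY,z).
\]

Take $X=e_j$ and $Y=f_j$, and sum over $j$. The terms containing $\Rm$ add up to $-\frac12S^*$. By \eqref{eq:A}, those containing $A$ add up to $\sum_i(\lambda_i^2-1)$. By Lemma~\ref{lem:P},
\[
\tr(JP_{e_j}P_{f_j})=-\tr(P_{e_j}^2)=|P_{e_j}|^2=|P_{f_j}|^2 ,
\]
so the remaining terms add up to $\frac18|P|^2$.
\end{proof}

\section{Nonpositive Ricci curvature in dimension three}
\label{sec:three}

In this section $n=1$. The functions $\lambda$ and $a$ are smooth, and the frame $e,f$ is defined up to a common sign. A skew endomorphism of a plane commutes with $J$, so $P=0$. Also $S^*=2K(e,f)$. Lemma~\ref{lem:T} becomes $K(e,f)=\lambda^2-1-T$. Adding the curvatures of Lemma~\ref{lem:budget}, we get
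\begin{equation}
\label{eq:ric}
\Ric(e,e)=2\lambda a-T,\qquad \Ric(f,f)=-2\lambda a-T .
\end{equation}

\begin{proposition}
\label{prop:ineq}
Let $M$ be closed and suppose that $\Ric(R,R)\le0$. Then
\[
\int_M\max\{\Ric(e,e),\Ric(f,f)\}=2\int_M(\lambda|a|-a)\ \ge\ 0 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:ric} the maximum equals $2\lambda|a|-T$. Apply Proposition~\ref{prop:stokes} and recall that $\lambda\ge1$.
\end{proof}

For the case of equality we need the mixed Ricci curvatures.

\begin{lemma}
\label{lem:mixed}
We have $\Ric(R,e)=f(\lambda)-2\lambda\theta(e)$ and $\Ric(R,f)=e(\lambda)+2\lambda\theta(f)$.
\end{lemma}

\begin{proof}
We use $D_Xe=\theta(X)f$ and $D_Xf=-\theta(X)e$, together with \eqref{eq:A} and $AR=0$. Modulo $R$,
\[
(\nabla_eA)f\equiv e(\lambda)e+2\lambda\theta(e)f,\qquad
(\nabla_fA)e\equiv-2\lambda\theta(f)e+f(\lambda)f .
\]
The first expression minus the second is $\Rm(e,f)R$. Its $e$-component is $\Ric(R,f)$, and its $f$-component is $-\Ric(R,e)$.
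\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ricci}]
Since $\Ric\le0$, both integrands in Proposition~\ref{prop:ineq} vanish identically. From $\lambda|a|=a$ we get
\begin{equation}
\label{eq:equality}
a\ge0,\qquad a(\lambda-1)=0 .
\end{equation}
By \eqref{eq:ric}, it follows that $\Ric(e,e)=0$ and $\Ric(f,f)=-4\lambda a$. We will use repeatedly that a null vector of a semidefinite form lies in its kernel.

We first show that $\lambda$ is constant. On the open set $U=\{\lambda>1\}$ we have $a=0$. So $e$ and $f$ both lie in the kernel of $\Ric$, and
\[
\Ric=\rho\,\alpha\otimes\alpha,\qquad \rho=2(1-\lambda^2).
\]
The scalar curvature on $U$ is $\rho$. Since $\Div R=0$ and $\nabla_RR=0$, the contracted Bianchi identity reads $R(\rho)\,\alpha=\frac12d\rho$. Evaluating on $R$ gives $R(\rho)=0$, and then $d\rho=0$. Thus $\lambda$ is locally constant on $U$. By continuity, each component of $U$ is also closed. So either $U=M$ or $U$ is empty, and $\lambda$ is constant in both cases.

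Next, $\Ric(R,e)=\Ric(R,f)=0$. For $\lambda>1$ we have just seen this. For $\lambda=1$ it follows from $\Ric(R,R)=0$. Lemma~\ref{lem:mixed} now gives $\theta(e)=\theta(f)=0$, and therefore
\[
[e,f]=\nabla_ef-\nabla_fe=-\theta(e)e-\theta(f)f-2R=-2R .
\]
The brackets $[R,e]=\dot e-Ae$ and $[R,f]=\dot f-Af$ are those of \eqref{eq:model}, where $a$ is so far a function. The Jacobi identity gives
\[
0=[[R,e],f]+[e,[R,f]]=-f(a)f-e(a)e .
\]
So $e(a)=f(a)=0$, and then $R(a)=-\frac12[e,f](a)=0$. Hence $a$ is constant.

On the universal cover the orthonormal frame $R,e,f$ is globally defined. Its vector fields are complete and satisfy \eqref{eq:model} with constant coefficients. They identify the cover with $G(\lambda,a)$. By \eqref{eq:equality}, either $a=0$, or $\lambda=1$ and $a\ge0$. The remaining assertions were checked in Section~\ref{sec:models}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:blair}]
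If $\Ric\le0$, Theorem~\ref{thm:ricci} shows that its eigenvalues are $(-c,0,0)$ with $c\ge0$. In particular $\Ric$ is not negative definite. If $c>0$, the kernel of $\Ric$ is a plane of sectional curvature $c/2>0$. So $K\le0$ forces $c=0$, and a Ricci-flat $3$-manifold is flat.
\end{proof}

\section{Nonpositive sectional curvature in higher dimensions}
\label{sec:higher}

For $n\ge2$ the tensor $P$ need not vanish. We eliminate it with an identity of Olszak \cite{Ol}, which we reprove in our notation. The combination $S+S^*$ that results is familiar from Blair's work on total scalar curvature \cite[Chapter 10]{Bl2}.

\begin{lemma}[Olszak]
\label{lem:olszak}
We have $|P|^2=2(S^*-S)+8n(n-1)$.
\end{lemma}

\begin{proof}
We use full tensor norms, so that $|\omega|^2=2n$. Lemma~\ref{lem:basic} gives $\nabla_R\omega=0$. For $x,y,z\in\xi$ we have
\[
(\nabla_x\omega)(y,z)=g(P_xy,z),\qquad (\nabla_x\omega)(y,R)=-g(Jy,Ax).
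\]
It follows that
\[
|\nabla\omega|^2=|P|^2+2|A|^2=|P|^2+4n+2\tr\sigma^2 .
\]
By Lemma~\ref{lem:P}, $P_{Jx}Jx=-P_xx$, so $\sum_kP_{x_k}x_k=0$. Also $\sum_kg(Jx_k,Ax_k)=2n$. Hence $\delta\omega=2n\alpha$, and $\Delta\omega=d\delta\omega=4n\omega$.

In an orthonormal basis of $TM$, the Weitzenb\"ock formula for $2$-forms is
\[
(\Delta\omega)_{pq}=(\nabla^*\nabla\omega)_{pq}+\sum_r(\Ric_{pr}\omega_{rq}+\Ric_{qr}\omega_{pr})-\sum_{r,s}\Rm_{pqsr}\,\omega_{rs}.
\]
Pair it with $\omega$. Since $|\omega|$ is constant, we obtain
\[
8n^2=|\nabla\omega|^2+2\bigl(S+\Ric(R,R)\bigr)-2S^* .
\]
By \eqref{eq:sum}, $\Ric(R,R)=2n-\tr\sigma^2$, and the lemma follows.
\end{proof}

\begin{lemma}
\label{lem:sign}
If every plane in $\xi$ has nonpositive curvature, then $S+S^*\le0$.
\end{lemma}

\begin{proof}
Clearly $S\le0$. The mean of $\Rm(x,Jx,Jx,x)$ over the unit sphere of $\xi$ is $1/(4n(n+1))$ times the sum of three contractions:
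\[
\sum_{k,l}\Rm(x_k,Jx_k,Jx_l,x_l)+\sum_{k,l}\Rm(x_k,Jx_l,Jx_k,x_l)+\sum_{k,l}\Rm(x_k,Jx_l,Jx_l,x_k).
\]
The first is $2S^*$ and the third is $S$. Replacing the basis $x_l$ by $Jx_l$ turns the second into $\sum_{k,l}\Rm(x_k,x_l,Jx_l,Jx_k)$, which equals $S^*$ by the first Bianchi identity. Hence $S+3S^*\le0$. Finally, $3(S+S^*)=(S+3S^*)+2S$.
\end{proof}

\begin{proposition}
\label{prop:main}
If $M$ is closed and $K\le0$, then
\[
\int_M\sum_{i=1}^n\bigl(\lambda_i^2+n-2-2na_i\bigr)\le0 .
\]
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:T} and \ref{lem:olszak} give $T=-\frac14(S+S^*)+\sum_i(\lambda_i^2+n-2)$. So the integrand is the smooth function $T-2na+\frac14(S+S^*)$. Apply Proposition~\ref{prop:stokes} and Lemma~\ref{lem:sign}.
\end{proof}

Write $F_i=\lambda_i^2+n-2-2na_i$. If $K(R,e_i)\le0$, Lemma~\ref{lem:budget} gives $2\lambda_ia_i\le\lambda_i^2-1$. Therefore
\begin{equation}
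\label{eq:poly}
\lambda_iF_i\ge p_n(\lambda_i),\qquad p_n(\lambda)=\lambda(\lambda^2-2)+n(1+\lambda-\lambda^2).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:57}]
Suppose that $K\le0$. We check that $p_2$ and $p_3$ are positive for $\lambda\ge1$. We have
\[
p_2(\lambda)=\lambda(\lambda-1)^2+(2-\lambda)=\lambda^2(\lambda-2)+2 .
\]
The first expression is positive for $1\le\lambda\le2$, and the second for $\lambda\ge2$. Also
\[
p_3(\lambda)=(\lambda-2)^2(\lambda+1)+(\lambda-1)>0 .
\]
By \eqref{eq:poly}, every $F_i$ is positive at every point. This contradicts Proposition~\ref{prop:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $n\ge2$, and let $\tau=(1+\sqrt5)/2$, so that $\tau^2=\tau+1$. Suppose that $K\le0$ and that $K(R,x)\ge-2\tau$ for every unit vector $x\in\xi$.

If $\lambda_i\le\tau$, then $1+\lambda_i-\lambda_i^2\ge0$. So $p_n(\lambda_i)\ge p_2(\lambda_i)>0$, and $F_i>0$ by \eqref{eq:poly}.

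If $\lambda_i>\tau$, the bound on $K(R,f_i)$ and Lemma~\ref{lem:budget} give
\[
2\lambda_ia_i\le2\tau+1-\lambda_i^2<\tau .
\]
So $2a_i<1$, and $F_i>\tau^2-2>0$. Again every $F_i$ is positive, which contradicts Proposition~\ref{prop:main}.
\end{proof}

\begin{remark}
The polynomial $p_4(\lambda)=(\lambda-2)(\lambda^2-2\lambda-2)$ is negative between $2$ and $1+\sqrt3$. This is why the proof of Theorem~\ref{thm:57} stops at dimension $7$.
\end{remark}

\section{Relations with Anosov flows and surgery}
\label{sec:anosov}

We now prove Theorem~\ref{thm:anosov}. Averaging a norm along an Anosov flow is a classical device, and metrics adapted to Anosov Reeb flows also appear in the work of Hozoori \cite{Ho1,Ho2}. Note that a compatible metric is determined by a metric on $\xi$ with area form $\omega$.

\begin{lemma}
\label{lem:average}
If the Reeb flow $\phi^t$ of a closed $3$-manifold is Anosov, there is a compatible metric for which $\sigma^2+\Lie_R\sigma$ is positive definite.
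\end{lemma}

\begin{proof}
We have $\xi=E^u\oplus E^s$. Restrict a Riemannian metric to $E^u$, and let $r_0=\frac{d}{dt}\big|_{t=0}\log|D\phi^tu|$ for nonzero $u\in E^u$. This is a continuous function on $M$. Its averages over orbit segments of some fixed length are bounded below by a constant $2c>0$.

Let $\chi$ be a smooth probability density on $\mathbb R$ with compact support, and put $\chi_L(t)=L^{-1}\chi(t/L)$. Define a new norm on $E^u$ by
\[
\log\|u\|=\int\chi_L(t)\log|D\phi^tu|\,dt .
\]
Its expansion rate is $r=\int\chi_L(t)\,r_0\circ\phi^t\,dt$. For large $L$ we have $r\ge c$, while $R(r)=O(1/L)$. Fix $L$ so that $|R(r)|<r^2$.

Let $g_1$ be the continuous metric on $\xi$ with area form $\omega$ that extends this norm and makes $E^u$ orthogonal to $E^s$. It is smooth along the flow. In the invariant splitting, $\sigma=\mathrm{diag}(r,-r)$, so
\[
\sigma^2+\Lie_R\sigma=\mathrm{diag}\bigl(r^2+R(r),\,r^2-R(r)\bigr)>0 .
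\]

This inequality is an open condition on $g_1$, $\Lie_Rg_1$ and $\Lie_R^2g_1$ in the uniform topology. To make the metric smooth, consider $\int\chi_\delta(t)\,(\phi^t)^*g'\,dt$, where $g'$ is a smooth metric on $\xi$. Choose first $\delta$ small, and then $g'$ uniformly close to $g_1$. The result is smooth and is close to $g_1$, together with its first two Lie derivatives. Since $\omega$ is invariant, this remains true after we multiply by the function that restores the area form $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anosov}]
Take the metric $g$ of Lemma~\ref{lem:average}. By \eqref{eq:lie}, $\dot\sigma=\Lie_R\sigma+2J\sigma$. So \eqref{eq:jacobi} can be written as
\[
\Jac=1-\sigma^2-\Lie_R\sigma-2J\sigma .
\]
The metric $\epsilon^2\alpha\otimes\alpha+\epsilon\,g|_\xi$ is compatible with $\epsilon\alpha$ and has the same $J$. Its Reeb field is $R/\epsilon$, and $\sigma$ is replaced by $\sigma/\epsilon$. Its Jacobi operator is therefore
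\[
1-\epsilon^{-2}(\sigma^2+\Lie_R\sigma)-2\epsilon^{-1}J\sigma ,
\]
which is negative definite for all small $\epsilon$.
\end{proof}

\begin{thebibliography}{EKM12}

\bibitem[BST26]{BST} T.~Barthelm\'e, F.~Salmoiraghi and C.~C.~Tsang, \emph{There is only one transitive Anosov flow (in dimension 3, with orientable foliations, up to bicontact padding and Goodman surgeries)}, arXiv:2611.00977.

\bibitem[Bla76]{Bl1} D.~E.~Blair, \emph{On the non-existence of flat contact metric structures}, T\^ohoku Math. J. 28 (1976).

\bibitem[Bla10]{Bl2} D.~E.~Blair, \emph{Riemannian geometry of contact and symplectic manifolds}, second edition, Birkh\"auser, 2010.

\bibitem[BKP95]{BKP} D.~E.~Blair, T.~Koufogiorgos and B.~J.~Papantoniou, \emph{Contact metric manifolds satisfying a nullity condition}, Israel J. Math. 91 (1995).

\bibitem[BP98]{BP} D.~E.~Blair and D.~Perrone, \emph{Conformally Anosov flows in contact metric geometry}, Balkan J. Geom. Appl. 3 (1998).

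\bibitem[ET98]{ET} Y.~Eliashberg and W.~Thurston, \emph{Confoliations}, University Lecture Series 13, American Mathematical Society, 1998.

\bibitem[EKM12]{EKM} J.~Etnyre, R.~Komendarczyk and P.~Massot, \emph{Tightness in contact metric 3-manifolds}, Invent. Math. 188 (2012).

\bibitem[FH13]{FH} P.~Foulon and B.~Hasselblatt, \emph{Contact Anosov flows on hyperbolic 3-manifolds}, Geom. Topol. 17 (2013).

\bibitem[GY86]{GY} L.~Z.~Gao and S.-T.~Yau, \emph{The existence of negatively Ricci curved metrics on three manifolds}, Invent. Math. 85 (1986).

\bibitem[Hoz20]{Ho1} S.~Hozoori, \emph{Dynamics and topology of conformally Anosov contact 3-manifolds}, Differential Geom. Appl. 73 (2020).

\bibitem[Hoz21]{Ho2} S.~Hozoori, \emph{Ricci curvature, Reeb flows and contact 3-manifolds}, J. Geom. Anal. 31 (2021).

\bibitem[Hoz24]{Ho3} S.~Hozoori, \emph{Symplectic geometry of Anosov flows in dimension three and bi-contact topology}, Adv. Math. 450 (2024).

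\bibitem[Kro12]{Kr} V.~Krouglov, \emph{A note on the conjecture of Blair in contact Riemannian geometry}, Tohoku Math. J. 64 (2012).

\bibitem[Lot10]{Lo} A.~Lotta, \emph{Non-existence of homogeneous contact metric manifolds of nonpositive curvature}, Tohoku Math. J. 62 (2010).

\bibitem[Mil76]{Mi} J.~Milnor, \emph{Curvatures of left invariant metrics on Lie groups}, Adv. Math. 21 (1976).

\bibitem[Mit95]{Mit} Y.~Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995).

\bibitem[Ols79]{Ol} Z.~Olszak, \emph{On contact metric manifolds}, T\^ohoku Math. J. 31 (1979).

\bibitem[Ruk98]{Ru} P.~Rukimbira, \emph{A characterization of flat contact metric geometry}, Houston J. Math. 24 (1998).

\bibitem[Sal21]{Sal} F.~Salmoiraghi, \emph{Surgery on Anosov flows using bi-contact geometry}, arXiv:2104.07109.

\bibitem[Zeg95]{Ze} A.~Zeghib, \emph{Subsystems of Anosov systems}, Amer. J. Math. 117 (1995).

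\end{thebibliography}

\end{document}
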